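\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{te}{Theorem}[section]
\newtheorem{lm}[te]{Lemma}
\newtheorem{co}[te]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Linear independence measure for $\zeta(2k+1)/\pi^{2k+1}$]
{An effective measure of linear independence for the numbers $\zeta(2k+1)/\pi^{2k+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for large $n$, the vector $(\zeta(3)/\pi^3,\ldots,\zeta(2n+1)/\pi^{2n+1})$ stays away from every rational subspace of dimension at most $c\sqrt n/(\log n)^5$. The lower bound for the distance is effective and is a power of the height. In particular, these numbers have a finite exponent of simultaneous rational approximation, and at least $c\sqrt n/(\log n)^5$ of them are linearly independent over $\Q$. By Zagier's formula and its odd variant, the last assertion also holds for the Hoffman elements $\zeta(2,\ldots,2,3,2,\ldots,2)$ of weight $2n+1$ and for the corresponding multiple $t$-values. Apart from Feldman's transcendence measure for $\pi$, the proof is elementary.
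\end{abstract}

\maketitle

\section{Introduction and statement of results}

For positive integers $k_1,\ldots,k_r$ with $k_r>1$, the multiple zeta value
$$\zeta(k_1,\ldots,k_r)=\sum_{1\leq n_1<\cdots<n_r}\frac{1}{n_1^{k_1}\cdots n_r^{k_r}}$$
is said to have weight $k_1+\cdots+k_r$. Summing over odd $n_i$ only gives the multiple $t$-value $t(k_1,\ldots,k_r)$. Brown \cite{Brown} proved Hoffman's conjecture \cite{Hoffman} that the multiple zeta values with entries $2$ and $3$ span all the others. His proof, and Murakami's analogue \cite{Murakami} for $t$-values, depend on the evaluation of
$$H(a,b)=\zeta(\underbrace{2,\ldots,2}_{a},3,\underbrace{2,\ldots,2}_{b}),\qquad
T(a,b)=t(\underbrace{2,\ldots,2}_{a},3,\underbrace{2,\ldots,2}_{b}).$$
Put
$$\rho_k=\frac{\zeta(2k+1)}{\pi^{2k+1}}\qquad(k\geq1).$$
For $a+b+1=n$, the formulas of Zagier \cite{Zagier} and Murakami \cite{Murakami} read
\begin{align}
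\frac{H(a,b)}{\pi^{2n+1}}&=\sum_{k=1}^{n}\frac{2(-1)^k}{(2n-2k+1)!}
\left[\binom{2k}{2a+2}-(1-4^{-k})\binom{2k}{2b+1}\right]\rho_k,\label{eq:Zagier}\\
\frac{T(a,b)}{\pi^{2n+1}}&=\sum_{k=1}^{n}\frac{(-1)^{k+1}}{4^n(2n-2k)!}
\left[\binom{2k}{2a+1}+(1-4^{-k})\binom{2k}{2b+1}\right]\rho_k.\label{eq:Murakami}
\end{align}
Thus the arithmetic of these elements in a fixed weight is that of the numbers $\rho_k$.
\vspace{0.3cm}

Lai, Lupu and Orr \cite{LLO} gave elementary proofs of both formulas. They conjectured that every $\rho_k$ is transcendental and pointed out that the existence of one irrational $\rho_k$ was unknown. They showed that a common denominator of $\rho_{a+1},\ldots,\rho_{2a+1}$, if there is one, is at least $(2a+2)!$; compare Haynes and Zudilin \cite{HZ}.

The odd zeta values themselves have been more accessible. Ap\'ery \cite{Apery} proved that $\zeta(3)$ is irrational, and Fauzan \cite{Fauzan} did the same for $\zeta(5)$. Ball and Rivoal \cite{BR} showed that the first $n$ odd zeta values span a space of dimension $\gg\log n$, and Fischler \cite{Fischler} improved this to $\gg\sqrt{n/\log n}$. See also \cite{FLSZ} for the number of irrational values, and \cite{Lai} for the irrationality of $\zeta(3)/\pi^4$. These results do not exclude that all the $\rho_k$ are rational, since in that case each of them would follow from the transcendence of $\pi$.
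\vspace{0.3cm}

Our main result is the following.

\begin{te}\label{thm:main}
There are effectively computable absolute constants $c>0$ and $n_0$ with the following property. Let $n\geq n_0$ and $\delta$ be integers, and let $H$ be real, with
$$1\leq\delta\leq\frac{c\sqrt n}{(\log n)^5},\qquad H\geq\exp(n^5).$$
Then, for all integers $v_{\nu,k}$ with $|v_{\nu,k}|\leq H$ and all real $\theta_1,\ldots,\theta_\delta$,
\begin{equation}\label{eq:main}
\max_{1\leq k\leq n}\left|\frac{\zeta(2k+1)}{\pi^{2k+1}}-\sum_{\nu=1}^{\delta}\theta_\nu v_{\nu,k}\right|\geq H^{-n}.
\end{equation}
\end{te}

We take $n_0$ so large that $\delta_n=\lfloor c\sqrt n/(\log n)^5\rfloor$ is positive for $n\geq n_0$. In terms of rational approximations and linear forms, the theorem gives

\begin{co}\label{cor:forms}
Let $n\geq n_0$.
\begin{enumerate}
\item[(i)] For all integers $q\geq\exp(n^5)$ and $p_1,\ldots,p_n$, we have
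$$\max_{1\leq k\leq n}|\rho_k-p_k/q|\geq q^{-n}.$$
\item[(ii)] If $H\geq\exp(n^4)$ and $\ell_1,\ldots,\ell_{n-\delta_n}$ are linearly independent linear forms with integer coefficients of absolute value at most $H$, then
$$\max_i|\ell_i(\rho_1,\ldots,\rho_n)|\geq H^{-3n^2}.$$
\end{enumerate}
\end{co}

Its qualitative content is

\begin{co}\label{cor:dim}
For $n\geq n_0$, each of the sets
$$\{\rho_1,\ldots,\rho_n\},\quad\{H(a,b):a+b=n-1\},\quad\{T(a,b):a+b=n-1\}$$
spans a $\Q$-vector space of dimension greater than $c\sqrt n/(\log n)^5$. In particular, $\zeta(2k+1)/\pi^{2k+1}$ is irrational for infinitely many $k$.
\end{co}

A preprint of December 2026 \cite{Joint} derives the algebraic independence of a family of numbers containing the odd zeta values from a newly announced general theorem on periods. We have not verified that work, and nothing here depends on it. The algebraic independence of $\pi,\zeta(3),\zeta(5),\ldots$ would give the full dimension $n$ in Corollary \ref{cor:dim}, of which we would then have only a weaker form with an independent proof. It would not give Theorem \ref{thm:main} or Corollary \ref{cor:forms}, because algebraically independent numbers can have arbitrarily good simultaneous rational approximations.
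\vspace{0.3cm}

\textbf{Organization of the paper and description of the proofs.}
Section \ref{sec:prelim} contains facts about Hurwitz zeta functions and binomial polynomials, and a lower bound for an integer polynomial together with its derivatives at $2\pi\sqrt{-1}$. In Section \ref{sec:aux} we assume that \eqref{eq:main} fails and construct a linear combination of Hurwitz zeta functions of $u$ whose coefficients are polynomials in $u$, $\pi$ and a periodic exponential. The periodic coefficients remove all zeta values from its Taylor expansions at the integers, up to a small error. What remains are small polynomials in $\pi$, of degree about $n$. They are not small enough for a transcendence measure to apply directly. However, we also make their first $s$ derivatives small, with $s$ of order $(\log n)^3$, and this forces them to vanish (Theorem \ref{thm:aux}). In Section \ref{sec:zero} we show that so much vanishing is impossible (Theorem \ref{thm:zero}). Theorem \ref{thm:main} follows from these two theorems. The corollaries are proved in Section \ref{sec:cor}, and the last section discusses the limits of the method.

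Several ingredients are borrowed. The general scheme is that of Gelfond and Schneider. Fischler \cite{Fischler} used Siegel's lemma for odd zeta values, and removing harmonic sums by a polynomial with consecutive integer zeros is familiar from that work and from the hypergeometric constructions. Multiplicity in the transcendental variable goes back to Chudnovsky's redundant variables \cite{Chudnovsky}, and Lemma \ref{lem:mult} is a variant of the criterion of Laurent and Roy \cite{LR}. The zero estimate is a difference analogue of Shidlovsky's lemma, in the spirit of \cite{BB}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n$ is a large integer, $D\geq n^4$ is an integer, and
$$L=\log n,\qquad\omega=2\pi\sqrt{-1}.$$
The letter $C$ denotes effective absolute positive constants, not always the same. Factors bounded by $D^C\exp(Cn^3)$ are at most $e^D$ for large $n$, and we absorb them in this way without comment. We write $\|Q\|$ for the sum of the absolute values of the coefficients of a polynomial $Q$, and $[x^i]$ for the coefficient of $x^i$.

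The functions
$$Z_1(u)=\sum_{k\geq1}\left(\frac1{u+k}-\frac1k\right),\qquad Z_j(u)=\sum_{k\geq1}\frac1{(u+k)^j}\quad(j\geq2)$$
are holomorphic for $\operatorname{Re}u>-1$, and $|Z_j(u)|\leq2(1+|u|)$ for $\operatorname{Re}u\geq0$. With the convention $\zeta(1)=0$, we have, near $x=0$ and for integers $m\geq0$,
\begin{gather}
Z_j(x)=\sum_{i\geq0}\binom{-j}{i}\zeta(i+j)x^i,\label{eq:taylor}\\
Z_j(m+x)=Z_j(x)-h_{m,j}(x),\qquad h_{m,j}(x)=\sum_{k=1}^m\frac1{(k+x)^j}.\label{eq:shift}
\end{gather}

Let $d_D=\operatorname{lcm}(1,\ldots,D)$ and $\Delta=\gcd(D!^2,d_D^{2n})$.

\begin{lm}\label{lem:binom}
For integers $0\leq r\leq D$ and $0\leq m\leq2D$, the number $[x^i]\binom{m+x}{r}$ belongs to $d_D^{-i}\Z$ and has absolute value at most $4^D$. Moreover, $\Delta\leq e^{CDL}$.
\end{lm}

\begin{proof}
We have $\binom{m+x}{r}=\sum_l\binom m{r-l}\binom xl$, and
$$\binom xl=\pm\frac xl\prod_{k=1}^{l-1}\left(1-\frac xk\right)\qquad(l\geq1).$$
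This gives the denominators. It also gives $\|\binom xl\|=1$, whence the bound $2^m\leq4^D$. Finally, the estimates of Chebyshev and Mertens and the inequality $D/n\geq D^{3/4}$ give
$$\log\Delta\leq\sum_{p\leq D/n}2n\log D+\sum_{D/n<p\leq D}\frac{2D\log p}{p-1}\leq CDL.\qedhere$$
\end{proof}

The only non-elementary result we need is Feldman's measure for $\pi$.

\begin{lm}[{\cite{Feldman}; see \cite[Theorem 2]{NW} for explicit constants}]\label{lem:feldman}
If $Q\in\Z[\lambda]$ has degree $d\geq1$, then
$$|Q(\pi)|\geq\exp\bigl(-Cd\log(2d)\,(\log\|Q\|+d\log(2d))\bigr).$$
\end{lm}

Applying it to $Q(2\sqrt{-1}\lambda)Q(-2\sqrt{-1}\lambda)$, we get the same bound for $|Q(\omega)|$, with another $C$. The next lemma gains a factor $s$ in the exponent when $s$ derivatives are considered together.

\begin{lm}\label{lem:mult}
Let $s$ be even, $2\leq s\leq n$, and let $V\geq n^3$. If $p\in\Z[\lambda]$ is nonzero, $\deg p\leq2n$ and $\|p\|\leq e^V$, then
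$$\max_{0\leq k<s}|p^{(k)}(\omega)|\geq\exp(-CnLV/s).$$
\end{lm}

\begin{proof}
Put $\tau=s/2$. For nonzero $Q\in\Z[\lambda]$, let $K(Q)$ be $(4n)^{\deg Q}$ times the Mahler measure of $Q$. Then $K$ is multiplicative, $\|Q\|\leq K(Q)$, and $K(p)\leq e^{2V}$. Write $p=p_1p_2$ in $\Z[\lambda]$, where $p_1$ is the product of the full powers of the nonconstant irreducible factors of multiplicity greater than $\tau$.

Let $Q$ be one of these factors. Then $\deg Q\leq4n/s$ and $K(Q)\leq e^{2V/\tau}$. By Lemma \ref{lem:feldman},
$$|Q(\omega)|\geq K(Q)^{-\kappa},\qquad\kappa=CnL/s\geq1.$$
For $|\lambda-\omega|\leq1$ we have $|Q'(\lambda)|\leq16^{\deg Q}\|Q\|\leq K(Q)^2$. Hence $|Q(\lambda)|\geq K(Q)^{-\kappa-1}$ on the disc $|\lambda-\omega|\leq e^{-2V(\kappa+3)/\tau}$. It follows that $|p_1|\geq e^{-2V(\kappa+1)}$ on this disc. By Cauchy's inequalities, the derivatives of $1/p_1$ at $\omega$ of order less than $s$ are at most $e^{C\kappa V}$ in absolute value. Therefore
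$$\varepsilon:=\max_{k<s}|p_2^{(k)}(\omega)|\leq e^{C\kappa V}\max_{k<s}|p^{(k)}(\omega)|.$$

It remains to show that $\varepsilon\geq e^{-CnV/s}$. Let $d=\deg p_2$. If $d<s$, then $p_2^{(d)}$ is a nonzero integer and $\varepsilon\geq1$. Suppose $d\geq s$. Every root $z$ of $p_2$ has multiplicity at most $\tau$, so $\sum_{k\leq\tau}a^kp_2^{(k)}(z)$ is a nonzero polynomial in $a$. Hence there is an integer $1\leq a\leq2n\tau+1$ for which
$$q=\sum_{k=0}^{\tau}a^kp_2^{(k)}$$
has no root in common with $p_2$. Note that $\deg q=d$. Compute the resultant of $p_2$ and $q$ from the Sylvester matrix in powers of $\lambda-\omega$. All entries are bounded by $e^{CV}$. The $\tau$ rows belonging to $(\lambda-\omega)^k$, $k<\tau$, involve only derivatives of $p_2$ of order less than $s$, so their entries are bounded by $\varepsilon e^{CV}$. Since the resultant is a nonzero integer,
$$1\leq(2d)!\,e^{2dCV}\varepsilon^\tau,$$
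which gives the claim.
\end{proof}

\section{The auxiliary function}\label{sec:aux}

Let $A\geq1000$ be an absolute constant, to be fixed at the end of this section. The constants $C$ will not depend on $A$, although $n_0$ will. Put $c=1/(100A^{10})$ and
$$s=2\left\lfloor\frac{A^5L^3}2\right\rfloor,\quad M=\left\lfloor\frac n{A^4L}\right\rfloor,\quad J=\lfloor A^4L^2\sqrt n\rfloor,\quad D=\left\lceil\frac{\log H}L\right\rceil.$$
Under the hypotheses of Theorem \ref{thm:main}, and for $n$ large, we have $D\geq n^4$,
\begin{equation}\label{eq:par1}
48(\delta+1)s^2n\leq MJ,\qquad1600s^2M\leq J^2L,\qquad sM\geq\tfrac12AnL^2,
\end{equation}
and
\begin{equation}\label{eq:par2}
2s\leq M,J\leq n/2,\qquad4sn\leq MJ,\qquad600MJ^2\leq sn^2.
\end{equation}

Call a tuple $P=(P_1,\ldots,P_J)$ of polynomials in $\Q[u,Y,\lambda]$ \emph{admissible} if
$$\deg_uP_j<2D,\qquad\deg_YP_j<M,\qquad\deg_\lambda P_j<J$$
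for every $j$. To such a tuple we attach the power series in $x$
$$E_m(x,Y,\lambda)=\sum_{j=1}^JP_j(m+x,Y,\lambda)\,h_{m,j}(x).$$
The aim of this section is to prove

\begin{te}\label{thm:aux}
Suppose that \eqref{eq:main} fails. Then there is a nonzero admissible tuple $P$ such that
\begin{equation}\label{eq:vanish}
E_m(x,e^{\lambda x+y},\lambda)=0\quad\text{in }\ \Q[\lambda,x,y]/(x^n,y^s)
\end{equation}
for all integers $m$ with $D/2\leq m\leq D$.
\end{te}

We look for $P$ in a form that keeps the denominators of $E_m$ small. Take $N=MJ^2D$ integer unknowns $z_{j,r,l,g}$ and put
$$R_j=\sum_{0\leq r<D}\ \sum_{0\leq l<M}\ \sum_{0\leq g<J}z_{j,r,l,g}\binom urY^l\lambda^g\qquad(1\leq j\leq J).$$
With $b(u)=\binom uD$, define
\begin{equation}\label{eq:P}
P_j=\sum_{r=0}^{J-j}(-1)^r\frac{b^{(r)}(u)}{r!}R_{j+r}.
\end{equation}
This tuple is admissible. It is nonzero if $z\neq0$, since $P_j=bR_j$ for the largest $j$ with $R_j\neq0$. We write $|z|=\max|z_{j,r,l,g}|$.

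\begin{lm}\label{lem:denom}
For $0\leq m\leq D$ and $i<n$, we have $\Delta\,[x^i]E_m\in\Z[Y,\lambda]$ and $\|[x^i]E_m\|\leq|z|e^{CD}$.
\end{lm}

\begin{proof}
The size estimate follows from Lemma \ref{lem:binom}. The same lemma shows that, for $1\leq k\leq D$, the coefficient of $x^i$ in
$$\frac{b^{(r)}(m+x)}{r!}\,R_{j+r}(m+x,Y,\lambda)\,(k+x)^{-j}$$
has denominator dividing $d_D^{i+j+r}$, which divides $d_D^{2n}$.

On the other hand, \eqref{eq:P} says that $\sum_jP_jv^{-j}$ is the polar part at $v=0$ of $b(u-v)\sum_jR_jv^{-j}$. Thus
$$\sum_jP_jv^{-j}=b(u-v)\sum_jR_jv^{-j}+U,\qquad D!^2U\in\Z[u,v,Y,\lambda].$$
Substitute $u=m+x$ and $v=k+x$, where $1\leq k\leq m$. Then $b(u-v)=b(m-k)=0$. Summing over $k$, we see that $D!^2E_m$ has integer coefficients. So the denominators divide both $d_D^{2n}$ and $D!^2$.
\end{proof}

For an expression $F$ that is polynomial in $Y$ and $\lambda$, write
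$$F^{\alpha,\beta}=(Y\partial_Y)^\alpha\partial_\lambda^\beta F\qquad(0\leq\alpha<2s,\quad0\leq\beta<s).$$
Our auxiliary functions are the $2s^2$ functions
$$\Phi_{\alpha,\beta}(u)=\sum_{j=1}^JP_j^{\alpha,\beta}(u,e^{\omega u},\omega)\,Z_j(u).$$

To describe the zeta values in their Taylor expansions, define, for a sequence $\eta=(\eta_1,\ldots,\eta_{2n+1})$,
$$G_\eta^{\alpha,\beta}(u,x,\lambda)=\sum_{j=1}^JP_j^{\alpha,\beta}(u,e^{\lambda x},\lambda)\sum_{i=0}^{n-1}\binom{-j}i\eta_{i+j}\lambda^{i+j}x^i.$$
This is linear in $\eta$. Put $\xi_k=\zeta(k)/\omega^k$. Since $e^{\omega m}=1$, formulas \eqref{eq:taylor} and \eqref{eq:shift} give
\begin{equation}\label{eq:split}
\Phi_{\alpha,\beta}(m+x)\equiv G_\xi^{\alpha,\beta}(m+x,x,\omega)-E_m^{\alpha,\beta}(x,e^{\omega x},\omega)\pmod{x^n}.
\end{equation}

Define rational sequences $\eta^{(0)},\ldots,\eta^{(\delta)}$ by
$$\eta^{(0)}_{2k}=\xi_{2k}=-\frac{B_{2k}}{2(2k)!},\qquad\eta^{(\nu)}_{2k+1}=(-4)^{-k}v_{\nu,k}\qquad(1\leq k\leq n,\ 1\leq\nu\leq\delta),$$
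all other entries being zero. Here $B_{2k}$ is a Bernoulli number. We have $\xi_{2k+1}=(-4)^{-k}\rho_k/(2\sqrt{-1})$. So, if \eqref{eq:main} fails, then
\begin{equation}\label{eq:close}
\max_k|\xi_k-\eta_k|\leq H^{-n}\qquad\text{for}\quad\eta=\eta^{(0)}+\frac1{2\sqrt{-1}}\sum_{\nu=1}^\delta\theta_\nu\eta^{(\nu)}.
\end{equation}

\begin{lm}\label{lem:siegel}
There is a nonzero $z\in\Z^N$ with $|z|\leq e^{CDL}$ such that, for all $\alpha,\beta$:
\begin{enumerate}
\item[(a)] $G_{\eta^{(\nu)}}^{\alpha,\beta}\equiv0\pmod{x^n}$ identically in $u$ and $\lambda$, for $0\leq\nu\leq\delta$;
\item[(b)] $|\Phi_{\alpha,\beta}(u)|\leq8e^{-MD}$ for $|u-D|\leq3D/5$.
\end{enumerate}
\end{lm}

\begin{proof}
We first count the equations in (a). The polynomial $[x^i]G_\eta^{\alpha,\beta}$ has degree less than $2D$ in $u$. Every power of $x$ in $G_\eta^{\alpha,\beta}$ comes with the same power of $\lambda$. So the only powers of $\lambda$ in this polynomial are $\lambda^{i+j+g-\beta}$, with $1\leq j\leq J$ and $0\leq g<J$, and there are fewer than $2J$ of them. We require the coefficient of each of these powers to vanish at $u=0,\ldots,2D-1$. This expresses (a) by at most
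$$(\delta+1)\cdot2s^2\cdot n\cdot2J\cdot2D=8(\delta+1)s^2nJD$$
linear equations in $z$. By Lemma \ref{lem:binom}, their coefficients become integers after multiplication by $\Delta$ and by a positive integer at most $\exp(n^3)$. As $H\leq e^{DL}$, the absolute values of the coefficients of each equation then have sum at most $e^h$, where $h=C_1DL$ and $C_1\geq1$ is absolute.

Next, on the disc $|u-D|\leq D$, the polynomials $\binom ur$ with $r\leq D$ and $b^{(r)}(u)/r!$ are bounded by $\binom{3D}D\leq8^D$; for the latter, apply Cauchy's inequality on a circle of radius $1$. Also $|e^{\omega lu}|\leq e^{2\pi MD}$ there. Hence $|\Phi_{\alpha,\beta}|\leq|z|e^{7MD}$ on this disc. Write
$$\Phi_{\alpha,\beta}(D+Dw)=\sum_{k\geq0}\phi_{\alpha,\beta,k}w^k.$$
If $|z|\leq e^h$, then $|\phi_{\alpha,\beta,k}|\leq e^{8MD}$ for all $k$, because $h\leq MD$ for large $n$.

Now let $z$ run through the integer points of $[0,e^h]^N$. There are more than $e^{Nh}$ of them. Each linear form from (a) takes at most $e^{3h}$ values. The real and imaginary parts of the $\phi_{\alpha,\beta,k}$ with $k<20MD$ are $80s^2MD$ real numbers. The range of each is covered by at most $e^{10MD}$ intervals of length $e^{-MD}$. By \eqref{eq:par1},
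$$24(\delta+1)s^2nJDh\leq\frac{Nh}2,\qquad800s^2M^2D^2\leq\frac{Nh}2.$$
So two distinct points give the same values and the same intervals. Their difference $z$ satisfies (a), $|z|\leq e^h$, and $|\phi_{\alpha,\beta,k}|\leq2e^{-MD}$ for $k<20MD$. Since $(3/5)^{20}<e^{-10}$, for $|w|\leq3/5$ we obtain
$$|\Phi_{\alpha,\beta}(D+Dw)|\leq5e^{-MD}+\tfrac52e^{8MD}(3/5)^{20MD}\leq8e^{-MD}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aux}]
Take $z$ from Lemma \ref{lem:siegel}, and let $D/2\leq m\leq D$ and $i<n$. By (b) and Cauchy's inequality on $|x|=1$,
$$|[x^i]\Phi_{\alpha,\beta}(m+x)|\leq8e^{-MD}.$$
Let $\eta$ be as in \eqref{eq:close}. By (a), $G_\xi^{\alpha,\beta}\equiv G_{\xi-\eta}^{\alpha,\beta}\pmod{x^n}$ identically in $u$. Lemma \ref{lem:binom} therefore gives
$$|[x^i]G_\xi^{\alpha,\beta}(m+x,x,\omega)|\leq H^{-n}e^{CDL}\leq e^{-MD},$$
where we used $\log H>(D-1)L$. It follows from \eqref{eq:split} that
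\begin{equation}\label{eq:small}
|[x^i]E_m^{\alpha,\beta}(x,e^{\omega x},\omega)|\leq9e^{-MD}\qquad(i<n,\ \alpha<2s,\ \beta<s).
\end{equation}

Fix $\alpha<s$ and $i<n$, and consider
$$p(\lambda)=n!\,\Delta\,[x^i]E_m^{\alpha,0}(x,e^{\lambda x},\lambda).$$
By Lemma \ref{lem:denom}, we have $p\in\Z[\lambda]$ and $\|p\|\leq e^{CDL}$. Also $\deg p<n+J\leq2n$. The chain rule gives
$$\frac{d^k}{d\lambda^k}E_m^{\alpha,0}(x,e^{\lambda x},\lambda)=\sum_{\gamma=0}^k\binom k\gamma x^\gamma E_m^{\alpha+\gamma,k-\gamma}(x,e^{\lambda x},\lambda).$$
Hence \eqref{eq:small} implies that, for $k<s$ and $n$ large,
$$|p^{(k)}(\omega)|\leq9\cdot2^sn!\,\Delta\,e^{-MD}\leq e^{-MD/2}.$$
If $p\neq0$, then Lemma \ref{lem:mult} and the last inequality in \eqref{eq:par1} give
$$\max_{k<s}|p^{(k)}(\omega)|\geq\exp(-C_2nL^2D/s)\geq\exp(-2C_2MD/A),$$
with an absolute constant $C_2$ independent of $A$. We now fix $A\geq1000$ with $A>4C_2$. The two bounds are then incompatible, so $p=0$. Up to a nonzero factor, $p$ is the coefficient of $x^iy^\alpha$ in $E_m(x,e^{\lambda x+y},\lambda)$. This proves \eqref{eq:vanish}.
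\end{proof}

\section{The zero estimate}\label{sec:zero}

Condition \eqref{eq:vanish} amounts to about $sn^2D$ linear equations, while an admissible tuple has $2MJ^2D$ coefficients. We show that this count is correct up to a constant factor. This section is purely algebraic.

\begin{te}\label{thm:zero}
Assume \eqref{eq:par2} and $D\geq n^4$. If an admissible tuple $P$ satisfies \eqref{eq:vanish} for all integers $m$ with $D/2\leq m\leq D$, then $P=0$.
\end{te}

Let $\mathcal B=\Q[\lambda,x,y]/(x^n,y^s)$, and let $\varphi\colon\Q[Y,\lambda]\to\mathcal B$ be the $\Q[\lambda]$-algebra homomorphism with $\varphi(Y)=e^{\lambda x+y}$. Let $W_0\subset W\subset\Q[Y,\lambda]$ be the spaces of polynomials whose degrees in $Y$ and $\lambda$ are less than $M$ and $J$, respectively $2M$ and $2J$. We begin with a local statement.

\begin{lm}\label{lem:local}
For every nonzero $f\in W_0$, the $\Q[x]$-submodule of $\mathcal B$ generated by $\varphi(fW_0)$ has dimension at least $sn^2/8$ over $\Q$.
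\end{lm}

\begin{proof}
We first show that the elements $t^ge^{l(t+y)}$, with $0\leq g<J$ and $0\leq l<M$, span $\Q[t,y]/(t^n,y^s)$. Otherwise they are annihilated by a linear form $F\mapsto\Psi(\partial_t,\partial_y)F(0,0)$, where $\Psi(X,X')\neq0$ has degrees less than $n$ and $s$. This means that $\Psi(X,l)$ vanishes to order at least $J$ at $X=l$, for $0\leq l<M$. Write
$$\Psi(X,X')=\sum_{i=1}^ra_i(X')b_i(X),\qquad r\leq s,$$
with $b_1,\ldots,b_r$ linearly independent and of degree less than $n$, and with $a_1\neq0$ of degree less than $s$. The Wronskian of the $b_i$ is nonzero and has degree less than $sn$. Its product with $a_1(l)$ is the Wronskian of $\Psi(X,l),b_2,\ldots,b_r$, which vanishes to order at least $J-s$ at $X=l$. As $a_1(l)\neq0$ for at least $M-s$ values of $l$, we get $(M-s)(J-s)<sn$. This contradicts \eqref{eq:par2}.

Now put $t=\lambda x$. Since $t^ge^{l(t+y)}=x^g\varphi(\lambda^gY^l)$, the module in the statement contains $\varphi(f)\,x^at^iy^k$ for all $a,i,k\geq0$. The monomials $x^at^iy^k$ with $a+i<n-M$ and $k<s$ are linearly independent, and their number is at least $s(n-M)^2/2\geq sn^2/8$.

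It remains to see that multiplication by $\varphi(f)$ is injective on their span. Since $f$ vanishes at $Y=1$ to order less than $M$, the series $f(e^{\lambda x},\lambda)$ has order less than $M$ in $x$. Let $y^kF_k(x,\lambda)$ be the term of lowest order in $y$ of a nonzero element of the span. The coefficient of $y^k$ in the product is $f(e^{\lambda x},\lambda)F_k$. Its order in $x$ is less than $n$, so it is nonzero modulo $x^n$.
\end{proof}

Next we express the recurrence $h_{m+1,j}=h_{m,j}+(m+1+x)^{-j}$ by an operator. On the $\Q(u)$-vector space $\mathcal V=\Q(u)\otimes W^{J+1}$, with elements $\mathbf a=(a_0,\ldots,a_J)$, define the semilinear map
$$S\mathbf a=\Bigl(a_0(u+1)+\sum_{j=1}^J\frac{a_j(u+1)}{(u+1)^j},\ a_1(u+1),\ \ldots,\ a_J(u+1)\Bigr).$$
For an admissible tuple $P$, put $\mathbf p=(0,P_1,\ldots,P_J)$.

\begin{lm}\label{lem:constant}
If $P\neq0$, the $\Q(u)$-span of $\mathbf p,S\mathbf p,S^2\mathbf p,\ldots$ contains a vector $(f,0,\ldots,0)$ with $f\in W_0$ nonzero.
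\end{lm}

\begin{proof}
This span $\mathcal N_0$ is stable under $S$ and lies in $\Q(u)\otimes W_0^{J+1}$. We use the coordinates given by the monomial basis of $W_0$.

Suppose that $\mathcal N_0$ has no nonzero element of the form $(a_0,0,\ldots,0)$. Choose a nonzero $\mathbf a\in\mathcal N_0$ for which $(a_1,\ldots,a_J)$ has as few nonzero coordinates as possible, and normalize one of these to be $1$. In $S\mathbf a-\mathbf a$ there are fewer such coordinates, so $S\mathbf a=\mathbf a$. A periodic rational function is constant. Hence $a_1,\ldots,a_J$ do not depend on $u$, and
$$a_0(u+1)-a_0(u)=-\sum_{j=1}^J\frac{a_j}{(u+1)^j}.$$
Some coordinate of the right-hand side has a pole at $-1$ and no other pole. This is impossible. Indeed, if a rational function $r$ has integer poles, the smallest being $k_1$ and the largest $k_2$, then $r(u+1)-r(u)$ has poles at both $k_1-1$ and $k_2$. If $r$ has no integer poles, neither does $r(u+1)-r(u)$.

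So the vectors $(a_0,0,\ldots,0)$ in $\mathcal N_0$ form a nonzero $S$-stable subspace. Choose a nonzero one with as few nonzero coordinates as possible, one of them equal to $1$. As before it is fixed by $S$, and therefore does not depend on $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Suppose that $P\neq0$. By \eqref{eq:par2},
$$R:=\dim\mathcal V=4MJ(J+1)\leq8MJ^2\leq n^3/300.$$
Let $\mathcal N\subset\mathcal V$ be the $\Q(u)$-span of the vectors $S^k(w\mathbf p)$, where $w\in W_0$ and $k\geq0$. The spans obtained by bounding $k$ increase strictly until they become stationary, so the vectors with $k<R$ already span $\mathcal N$. Choose a basis among them and multiply it by $\prod_{l=1}^R(u+l)^J$. This gives a basis $\mathbf g_1,\ldots,\mathbf g_r$ of $\mathcal N$, with $r\leq R$, whose coordinates are polynomials in $u$ of degree at most $2D+JR\leq3D$. Let $\Omega(u)$ be a nonzero $r\times r$ minor of these coordinates. Then
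\begin{equation}\label{eq:degree}
\deg\Omega\leq3RD\leq24MJ^2D.
\end{equation}
Multiplication by $w$ commutes with $S$. So Lemma \ref{lem:constant} gives a nonzero $f\in W_0$ such that $(fw,0,\ldots,0)\in\mathcal N$ for all $w\in W_0$.

Let $m$ be an integer with $D/2\leq m\leq D-R$, and let $\mathcal O\subset\Q(u)$ be the local ring at $m$. Make $\mathcal B$ an $\mathcal O$-module by $u\mapsto m+x$. Define an $\mathcal O$-linear map
$$\operatorname{ev}_m\colon\mathcal O\otimes W^{J+1}\to\mathcal B,\qquad
\mathbf a\mapsto\varphi(a_0(m+x))+\sum_{j=1}^J\varphi(a_j(m+x))\,h_{m,j}(x),$$
where $\varphi$ is extended linearly in $x$. For vectors without poles at nonnegative integers, $\operatorname{ev}_m(S\mathbf a)=\operatorname{ev}_{m+1}(\mathbf a)$. Thus, for $k<R$, condition \eqref{eq:vanish} gives
$$\operatorname{ev}_m(S^k(w\mathbf p))=\varphi(w)\,E_{m+k}(x,e^{\lambda x+y},\lambda)=0.$$
Hence $\operatorname{ev}_m$ vanishes on $\Lambda'=\sum_i\mathcal O\mathbf g_i$.

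The larger module $\Lambda=\mathcal N\cap(\mathcal O\otimes W^{J+1})$ contains all the vectors $(fw,0,\ldots,0)$. By Lemma \ref{lem:local},
$$\dim_\Q\Lambda/\Lambda'\geq\dim_\Q\operatorname{ev}_m(\Lambda)\geq sn^2/8.$$
Projection to the $r$ coordinates defining $\Omega$ embeds $\Lambda$ in $\mathcal O^r$, and the image of $\Lambda'$ has codimension $\ord_m\Omega$ in $\mathcal O^r$. Therefore $\ord_m\Omega\geq sn^2/8$.

There are at least $D/3$ such integers $m$. Comparing with \eqref{eq:degree}, we obtain $sn^2\leq576MJ^2$, which contradicts \eqref{eq:par2}.
\end{proof}

Theorems \ref{thm:aux} and \ref{thm:zero} show that \eqref{eq:main} cannot fail. All the constants are effective, so Theorem \ref{thm:main} is proved.

\section{Linear forms and the Hoffman elements}\label{sec:cor}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
For (i), we may assume $|p_k|\leq q$ for all $k$, since $0<\rho_k<1/2$. Apply Theorem \ref{thm:main} with $\delta=1$, $\theta_1=1/q$ and $H=q$.

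For (ii), all minors of the matrix of the $\ell_i$ are bounded by $n!H^n\leq H^{2n}/n$. Fix a nonzero maximal minor. By Cramer's rule, the common kernel of the $\ell_i$ is spanned by $\delta_n$ integer vectors with entries bounded by $H^{2n}$. By the same rule, the vector $\rho=(\rho_1,\ldots,\rho_n)$ can be moved into this kernel by changing each coordinate by at most $H^{2n}\max_i|\ell_i(\rho)|$. Theorem \ref{thm:main}, with $H^{2n}$ in place of $H$, gives
$$\max_i|\ell_i(\rho)|\geq H^{-2n^2-2n}\geq H^{-3n^2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
If $\rho_1,\ldots,\rho_n$ span a space of dimension $\delta\leq\delta_n$, then the left-hand side of \eqref{eq:main} vanishes for suitable $\theta_\nu$ and integers $v_{\nu,k}$. Taking $H$ large contradicts Theorem \ref{thm:main}.

For the other two sets, it suffices to show that the $n\times n$ matrices formed by the square brackets in \eqref{eq:Zagier} and \eqref{eq:Murakami} are invertible. We recall the $2$-adic argument of Zagier \cite{Zagier} and Murakami \cite{Murakami}. Index the rows by $b=0,\ldots,n-1$ and multiply the $k$-th column by $4^k/(2k)$, which has positive $2$-adic valuation. The entries become $2$-adic integers congruent modulo $2$ to
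$$\frac1{2k}\binom{2k}{2b+1}=\frac1{2b+1}\binom{2k-1}{2b}.$$
This is $0$ for $k\leq b$ and $1$ for $k=b+1$. So both matrices are triangular modulo $2$, with ones on the diagonal.
\end{proof}

\section{Comments and remarks}

Our method does not prove the conjecture of \cite{LLO}, nor the irrationality of any specified $\rho_k$. One expects a bound of the form \eqref{eq:main}, with some exponent depending on $n$, for every $\delta<n$. We have made no attempt to optimize $c$, $n_0$ or the power of $\log n$.

The exponent $1/2$ has a simple origin, which we describe up to powers of $\log n$. The periodic coefficients can have degree about $n$, so about $\delta$ Hurwitz zeta functions are needed to cancel $\delta$ sequences to order $n$. Thus $J$ is at least of order $\delta$. Formula \eqref{eq:P}, which keeps the denominators small, mixes all $J$ weights, and this is why we use $J$ powers of $\lambda$. The zero estimate then requires $J^2$ to be at most of order $n$. A way of controlling the denominators that mixes fewer weights would be the natural route to a larger exponent.

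\begin{thebibliography}{99}

\bibitem{Apery} R. Ap\'ery, \emph{Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$}, Ast\'erisque \textbf{61} (1979), 11--13.

\bibitem{BR} K. Ball, T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146} (2001), 193--207.

\bibitem{BB} D. Bertrand, F. Beukers, \emph{\'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es}, Ann. Sci. \'Ecole Norm. Sup. \textbf{18} (1985), 181--192.

\bibitem{Brown} F. Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. \textbf{175} (2012), 949--976.

\bibitem{Chudnovsky} G. V. Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Math. Surveys Monogr. 19, Amer. Math. Soc., 1984.

\bibitem{Fauzan} Fauzan, \emph{$\zeta(5)$ is irrational}, preprint, September 2026.

\bibitem{Feldman} N. I. Feldman, \emph{On the measure of transcendence of the number $\pi$}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{24} (1960), 357--368.

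\bibitem{Fischler} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem{FLSZ} S. Fischler, L. Lai, J. Sprang, W. Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156.

\bibitem{HZ} A. Haynes, W. Zudilin, \emph{Hankel determinants of zeta values}, SIGMA \textbf{11} (2015), 101.

\bibitem{Hoffman} M. E. Hoffman, \emph{The algebra of multiple harmonic series}, J. Algebra \textbf{194} (1997), 477--495.

\bibitem{Joint} \emph{Joint algebraic independence of Gamma values, prime logarithms, odd zeta and even beta values}, preprint, arXiv:2612.21001.

\bibitem{Lai} L. Lai, \emph{The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$}, arXiv:2610.06838.

\bibitem{LLO} L. Lai, C. Lupu, D. Orr, \emph{Elementary proofs of Zagier's formula for multiple zeta values and its odd variant}, arXiv preprint, January 2022.

\bibitem{LR} M. Laurent, D. Roy, \emph{Criteria of algebraic independence with multiplicities and interpolation determinants}, Trans. Amer. Math. Soc. \textbf{351} (1999), 1845--1870.

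\bibitem{Murakami} T. Murakami, \emph{On Hoffman's $t$-values of maximal height and generators of multiple zeta values}, Math. Ann. \textbf{382} (2022), 421--458.

\bibitem{NW} Yu. Nesterenko, M. Waldschmidt, \emph{On the approximation of the values of exponential function and logarithm by algebraic numbers}, Mat. Zapiski \textbf{2} (1996), 23--42; arXiv:math/0002047.

\bibitem{Zagier} D. Zagier, \emph{Evaluation of the multiple zeta values $\zeta(2,\ldots,2,3,2,\ldots,2)$}, Ann. of Math. \textbf{175} (2012), 977--1000.

\end{thebibliography}

\end{document}
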